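\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\bD}{\mathbf D}
\newcommand{\sC}{\mathsf C}
\newcommand{\pp}{\mathsf p}
\newcommand{\ff}{\mathsf f}
\newcommand{\ucom}{\mathsf{ucom}}
\newcommand{\ufrob}{\mathsf{ufrob}}
\newcommand{\uifrob}{\mathsf{uifrob}}
\newcommand{\Pois}{\mathsf{Pois}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Map}{\mathrm{Map}}
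\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\dMod}{\text{-}\mathrm{Mod}}
\newcommand{\Comod}{\mathrm{Comod}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Disk}{\mathrm{Disk}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ori}{\mathrm{or}}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Frobenius structures and comodules over unital Hopf cooperads}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Naef and Willwacher identified comodules over the rational $n$-Poisson cooperad with modules over the PROP of involutive $n$-Frobenius algebras. We show that this is one instance of an equivalence of $\infty$-categories, valid over any commutative ring spectrum, between all unital Hopf cooperads and all PROPs of Frobenius type. For oriented manifolds of even dimension, the rational configuration space comodule becomes equivalent to a non-involutive homotopy Frobenius algebra with Pontryagin cocycles. In odd dimensions the top Pontryagin class obstructs such a description.
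\end{abstract}

\maketitle

\section{Introduction}

By an \emph{$n$-Frobenius algebra} we mean a unital graded commutative algebra $A$ with a $(-1)^n$-symmetric element $\Delta\in A\otimes A$ of degree $n$, on which multiplication by $a\otimes 1$ and by $1\otimes a$ agree. No counit is required. Multiplying the two factors of $\Delta$ gives the \emph{Euler class} $E$, and $A$ is \emph{involutive} if $E=0$. The basic example is the cohomology of an oriented $n$-manifold with its diagonal class. We write $\ufrob_n$ and $\uifrob_n$ for the rational PROPs governing these two kinds of algebras.

One would like this structure to exist naturally on cochains. Lambrechts and Stanley \cite{LS} built strict models for closed simply connected manifolds, but not functorially. Johnson-Freyd \cite{JF} found an obstruction to quasilocal structures on the real line. Recently Naef and Willwacher \cite[Theorem 1]{NW} constructed a monoidal Quillen equivalence between comodules over the cooperad $\Pois_n^c$ and modules over $\uifrob_n$. It takes Hopf comodules of configuration space type to homotopy $\uifrob_n$-algebras. Hence the rational configuration spaces of a parallelized manifold of dimension $n\geq 2$ carry the same information as a homotopy involutive Frobenius structure on its cochains.

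That theorem concerns a single cooperad over $\Q$, and it requires a trivialization of the fiberwise little disks operad. Here we prove it for every unital Hopf cooperad and with arbitrary coefficients. We also prove the converse: every PROP with a Frobenius-like normal form comes from a unique such cooperad.

\subsection{Results}
Let $\cV$ be the $\infty$-category of modules over a commutative ring spectrum $k$, or more generally any category as in Section \ref{sec:props}. For a PROP $\pp$ in $\cV$ we write $\pp(r,s)$ for the operations with $r$ outputs and $s$ inputs. Let $\ucom$ be the PROP of unital commutative algebras.

\begin{defi}\label{def:frob}
A PROP $\pp$ under $\ucom$ is \emph{of Frobenius type} if there are objects $Q(r)\in\cV$ and maps $q_r\colon Q(r)\to\pp(r,1)$, for $r\geq 1$, with the following properties.
\begin{enumerate}[(F1)]
\item For $1\leq i\leq r$, the two maps $Q(r)\to \pp(r,2)$ given by the operations $(a,b)\mapsto q_r(ab)$ and $(a,b)\mapsto q_r(a)\cdot b_i$ are homotopic. Here $b_i=1\otimes\cdots\otimes b\otimes\cdots\otimes 1$ has $b$ in position $i$.
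\item For $r,s\geq 0$, composition gives an equivalence
\[
\bigoplus_{\lambda}\Big(\bigotimes_{\beta\in\lambda}Q(|\beta|)\Big)\otimes\ucom(|\lambda|,s)\longrightarrow \pp(r,s),
\]
where $\lambda$ runs over the partitions of $\{1,\dots,r\}$ and $\beta$ over the blocks of $\lambda$.
\end{enumerate}
\end{defi}

No coherence data are involved in this definition. For example, let $\mathsf P$ be a dg properad over $\Q$ under the unital commutative operad. Suppose that $\mathsf P(0,s)=0$ and that inserting units gives quasi-isomorphisms $\mathsf P(r,s)\to \mathsf P(r,0)$. Then its PROP envelope is of Frobenius type, with $Q(r)=\mathsf P(r,1)$. This covers $\uifrob_n$ and $\ufrob_n$.

On the other side we consider unital Hopf cooperads $\sC$ up to coherent homotopy (Section \ref{sec:coop}). Their algebra of colors is arbitrary, which will accommodate tangential structures. No finiteness, connectivity or formality is assumed.

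\begin{thm}\label{thm:main}
There is an equivalence of $\infty$-categories
\[
\{\text{unital Hopf cooperads in }\cV\}\xrightarrow{\ \simeq\ }\{\text{PROPs of Frobenius type in }\cV\},\qquad \sC\mapsto\ff_\sC,
\]
where the morphisms on the right are all morphisms of PROPs under $\ucom$. It comes with a natural symmetric monoidal equivalence
\[
\Comod(\sC)\simeq \ff_\sC\dMod
\]
between the objectwise tensor product and Day convolution. This identifies the Hopf $\sC$-comodules of configuration space type with the homotopy $\ff_\sC$-algebras.
\end{thm}

For $\sC=\Pois_n^c$ and $n\geq2$ we find $\ff_\sC\simeq\uifrob_n$ (Corollary \ref{cor:pois}). This is the case treated in \cite{NW}.

Next we turn to manifolds. Write $C^*$ for cochains with coefficients in $k$. Call a space $Y$ \emph{small} if $C^*(Y)\otimes C^*(Z)\to C^*(Y\times Z)$ is an equivalence for all spaces $Z$. Finite complexes are small. If $k$ is a field or $\Z$, so is every space with degreewise finitely generated $k$-homology.

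\begin{thm}\label{thm:mfd}
Let $n\geq1$, and let $\xi\colon B\to BO(n)$ be a $k$-oriented vector bundle over a small space. The cochains of the operad of disks with $\xi$-structure form a unital Hopf cooperad $\sC_\xi$. The corresponding PROP $\ff_\xi$ has
\[
Q(r)\simeq \widetilde C^*\big(\mathrm{Th}(\xi^{\oplus (r-1)})\big)\simeq C^*(B)[-n(r-1)].
\]
For every small $\xi$-manifold $M$, the algebra $C^*(M)$ is a homotopy $\ff_\xi$-algebra, naturally in embeddings. Under Theorem \ref{thm:main} it corresponds to the Hopf comodule of cochains on the configuration spaces of $M$.
\end{thm}

This includes parallelized manifolds over the sphere spectrum, oriented manifolds over $\Z$, and unoriented manifolds over $\mathbb F_2$.

Now let $k=\Q$, and write $\sC_n^\ori$ and $\ff_n^\ori$ for the case $B=BSO(n)$. Let $\ufrob_n[p]$ be the PROP of $n$-Frobenius algebras with chosen elements $p_i$ of degree $4i$, for $1\leq i<n/2$. By a \emph{natural Frobenius structure} on $\xi$-manifolds we mean a lift of the functor $C^*$ from commutative algebras to homotopy $\ufrob_n$-algebras, in which $\Delta$ represents the diagonal class. The source of this functor is the $\infty$-category of small $\xi$-manifolds and embeddings.

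\begin{thm}\label{thm:oriented}
Let $k=\Q$ and $n\geq 1$.
\begin{enumerate}
\item The cohomology of $\ff_n^\ori$ is $\ufrob_n[p]$. There is an equivalence $\ff_n^\ori\simeq\ufrob_n[p]$ under $\ucom$ if and only if $n$ is even. Thus for even $n$
\[
\Comod(\sC_n^\ori)\simeq \ufrob_n[p]\dMod,
\]
and the Hopf comodules of configuration space type are the homotopy $n$-Frobenius algebras with Pontryagin cocycles.
\item Let $\xi\colon B\to BSO(n)$, with $B$ small and connected. A natural Frobenius structure on $\xi$-manifolds exists if and only if $n$ is even or $p_{(n-1)/2}(\xi)=0$ in $H^{2n-2}(B;\Q)$. Here $p_0=1$.
\end{enumerate}
\end{thm}

The case $n=1$ of part (2) is a functorial counterpart of the obstruction in \cite{JF}. The Euler class and the top Pontryagin class are the classes that Khoroshkin and Willwacher \cite{KW} found to govern the rotation action on the real little disks operad. Our formality statements rely on the equivariant formality theorem of Boavida de Brito, Cirici and Horel \cite{BCH}, and on a weight argument in the tradition of \cite{PetGT}.

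\begin{rem}
The idea of viewing the Frobenius PROP as a derived endomorphism PROP comes from the appendix of \cite{NW}. That appendix sketches a monoidal adjunction for Hopf dg categories, and an argument by weights that recovers the Poisson case. Filtering by partitions to compare powers of a space with its configuration spaces is also a known technique, see \cite{PetConf}. What we add is the normal form of the PROP for every cooperad, and the reconstruction of a cooperad from that normal form alone.
\end{rem}

\begin{rem}
We work with $\infty$-categories throughout and do not construct Quillen functors. For odd $n$ we do not give a small strict model of the non-formal PROP $\ff_n^\ori$. Tangential structures that are not $k$-orientable are not treated.
\end{rem}

\subsection*{Structure of the paper}
Section \ref{sec:background} fixes the definitions. Section \ref{sec:strat} extracts a filtration by partitions from the Frobenius axioms, and finds the same filtration on comodules. Section \ref{sec:proof} uses it to prove Theorem \ref{thm:main}. Theorems \ref{thm:mfd} and \ref{thm:oriented} are proved in Sections \ref{sec:mfd} and \ref{sec:oriented}.

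\section{Background and notation}\label{sec:background}

\subsection{Coefficients and PROPs}\label{sec:props}
Let $\cV$ be a stable, presentably symmetric monoidal, compactly generated $\infty$-category whose compact objects are the dualizable ones. Besides $\Mod_k$ we will use complexes with an extra weight grading. We write $\pi_*Z$ for the collection of groups of maps from compact objects to $Z\in\cV$. For an idempotent $e$ of a commutative algebra and a module $Z$, we write $eZ=Z[e^{-1}]$ for the corresponding summand.

A \emph{tensor category} is a commutative $\cV$-algebra in presentable $\infty$-categories, and a \emph{tensor functor} is a morphism of such. All $\Hom$'s take values in $\cV$. A right adjoint of a tensor functor that preserves colimits is automatically $\cV$-linear, since $\cV$ is generated by dualizable objects.

We encode a PROP $\pp$ by a tensor category $\pp\dMod$ with an object $x$ whose tensor powers are compact and generate under colimits and the action of $\cV$. We put
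\[
X[r]=\Hom(x^{\otimes r},X),\qquad \pp(r,s)=x^{\otimes s}[r].
\]
By Morita theory \cite{RZ}, $\pp\dMod$ is the category of enriched presheaves on the objects $x^{\otimes r}$. Its product preserves colimits and extends concatenation, so it is Day convolution. For a dg PROP over $\Q$ this is the derived category of left modules. A morphism of PROPs is a tensor functor preserving $x$. It is an equivalence if it is one on all $\pp(r,s)$.

A \emph{homotopy $\pp$-algebra} is a commutative algebra $X$ in $\pp\dMod$ such that $X[1]^{\otimes r}\to X[r]$ is an equivalence for all $r\geq0$. Equivalently, $\Hom(-,X)$ is symmetric monoidal on compact objects. If $X[1]$ is dualizable, taking duals turns such an algebra into a tensor functor $\pp\dMod\to\cV$.

Let $\Fin$ be the category of hereditarily finite sets. Then $\cU:=\ucom\dMod$ is $\Fun(\Fin,\cV)$ with the objectwise product, and $x(S)=\one^{\oplus S}$; compare \cite[Section 2.3]{NW}. For a PROP under $\ucom$ we denote the functor $\cU\to\pp\dMod$ by $N\mapsto\ul N$. Its right adjoint $X\mapsto (S\mapsto X[S])$ is lax symmetric monoidal and conservative, and it preserves colimits.

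\subsection{Unital Hopf cooperads}\label{sec:coop}
We record an operad by the nerve of its envelope together with the projection to $\Fin$, in the spirit of \cite{Barwick,BW}. Let $\bD$ be the category of simplices of $\Fin$. Its objects are the chains $\sigma=(S_0\to\cdots\to S_m)$, and there is a morphism $\sigma\alpha\to\sigma$ for each $\alpha\colon[l]\to[m]$. We also denote a chain by its list of arrows.

A \emph{unital cocategory} is a functor $\sC\colon\bD\to\CAlg(\cV)$ with the following properties.
\begin{enumerate}[(C1)]
\item The map $\sC(S_0\to S_1)\otimes_{\sC(S_1)}\cdots\otimes_{\sC(S_{m-1})}\sC(S_{m-1}\to S_m)\to\sC(\sigma)$ is an equivalence.
\item For $f\colon S\to T'$ and an injection $j\colon T'\to T$, the face maps $\sC(T)\to\sC(j)$ and $\sC(jf)\to\sC(f,j)$ are equivalences.
\end{enumerate}
For $A\in\CAlg(\cV)$, the spaces $\Map(\sC(\sigma),A)$ are then the spaces of lifts of $\sigma$ to an $\infty$-category $\cE(A)$ over $\Fin$. Condition (C2) says that an injection has a unique lift with given target, and that this lift is cartesian. For envelopes of operads, the existence of cartesian lifts of injections characterizes unitality \cite[Lemma 1.5]{KK}. Uniqueness says that the unary operations are invertible, so that they are absorbed in the space of colors.

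Using cartesian lifts, a lift of $\sigma$ restricts to a lift of any chain of subsets $\sigma'\subset\sigma$. By the Yoneda lemma this gives a \emph{restriction map} $\sC(\sigma')\to\sC(\sigma)$, natural in $[m]$. We call $\sC$ a \emph{unital Hopf cooperad} if in addition the following holds.
\begin{enumerate}
\item[(C3)] The map $\bigotimes_{t\in S_m}\sC(\sigma_t)\to\sC(\sigma)$ is an equivalence, where $\sigma_t$ is the chain of preimages of $t$.
\end{enumerate}
By (C1) it suffices to check this for $m\leq1$. Morphisms are natural transformations. A strict dg Hopf cooperad with $\Q$ in arities $0$ and $1$, such as $\Pois_n^c$, gives an example. One reads $\sigma$ as a forest and takes the tensor product over its vertices.

\subsection{Comodules}
Let $\sC$ be a unital cocategory. A \emph{comodule} is a $\sC$-module $X$ in $\Fun(\bD,\cV)$ such that
\[
\sC(\sigma)\otimes_{\sC(S_m)}X(S_m)\to X(\sigma)
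\]
is always an equivalence. The coaction along $f\colon S\to T$ is the map $X(S)\to X(f)\simeq\sC(f)\otimes_{\sC(T)}X(T)$. Comodules form a tensor category $\Comod(\sC)$, with colimits and products over $\sC$ computed objectwise. The formula $\ul N(\sigma)=\sC(\sigma)\otimes N(S_m)$ defines a tensor functor $\cU\to\Comod(\sC)$. Its right adjoint $X\mapsto X[-]$ is derived coinduction to the commutative cooperad.

A \emph{Hopf comodule} is a commutative algebra in $\Comod(\sC)$. Following \cite{Wil,NW}, it is \emph{of configuration space type} if the maps $X[1]^{\otimes r}\to X[r]$ are equivalences.

The category of all $\sC$-modules is a lax limit, hence equal to the end $\int_\sigma\Fun(\bD_{/\sigma},\Mod_{\sC(\sigma)})$ by \cite{GHN}. The last vertex functor $\bD_{/\sigma}\to[m]$ is the localization at the maps preserving the last vertex. Therefore
\begin{equation}\label{equ:end}
\Comod(\sC)\simeq\int_{\sigma\in\bD}\Fun([m],\Mod_{\sC(\sigma)}).
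\end{equation}

\section{The filtration by partitions}\label{sec:strat}

\subsection{Stratified PROPs}
Let $\Pi_S$ be the poset of partitions of $S$. Its minimum $\hat0$ is the partition into points, which we identify with $S$, and its maximum is $\hat 1$. For $\lambda\in\Pi_S$ let $u=u_\lambda\colon S\to\lambda$ be the quotient map, and let $v\colon\lambda\to S$ denote any section of $u$.

For a finite set $T$, let $N_T\in\CAlg(\cU)$ be the algebra of functions $N_T(S)=\one^{\Map(S,T)}$. Let $e_g$ be the idempotent belonging to $g\colon S\to T$. Then $u_*e_g=e_{\bar g}$ if $g=\bar g u$, and $u_*e_g=0$ if $g$ does not factor through $u$.

Let $\pp$ be any PROP under $\ucom$. For $X\in\pp\dMod$ and $\lambda\in\Pi_S$ define
\[
\Gamma_\lambda(X)=e_u\,(X\otimes\ul N_\lambda)[S].
\]
These functors to $\cV$ are linear and lax symmetric monoidal, and they preserve colimits. The maps $N_\lambda\to N_\mu$ for $\mu\leq\lambda$ make them a diagram on $\Pi_S^{op}$, which receives a monoidal map from $(-)[S]$. Put
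\[
\omega_S=\Gamma_{\hat0},\qquad R_S=\omega_S(\one),\qquad G_\lambda=\fib\big(\Gamma_\lambda\to\lim_{\mu<\lambda}\Gamma_\mu\big),\qquad Q_\lambda=G_\lambda(\one).
\]
Since $v_*e_{\id}\cdot e_u=e_u$, the section $v$ induces a monoidal map $v_*\colon\omega_\lambda\to\Gamma_\lambda$. Here $\omega_\lambda$ is the functor attached to the finite set $\lambda$. Thus the $\Gamma_\lambda$-module $G_\lambda$ is also a module over $\omega_\lambda$.

We call $\pp$ \emph{stratified} if the following always hold.
\begin{enumerate}[(S1)]
\item $X[S]\to\Gamma_{\hat1}(X)$ is an equivalence. (This is automatic for $S\neq\emptyset$.)
\item $R_T\otimes N(T)\to\omega_T(\ul N)$ is an equivalence for $N\in\cU$.
\item $Q_\lambda\otimes_{R_\lambda}\omega_\lambda(X)\to G_\lambda(X)$ is an equivalence.
\item If $X$ is an $\ul N_T$-module and $g\colon S\to T$, then $e_g$ and $v_*u_*e_g$ cut out the same summand of $G_\lambda(X)$.
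\end{enumerate}
Each condition is stable under colimits and the action of $\cV$, so it can be checked on generators. We say that $\pp$ has the \emph{K\"unneth property} if the product map
\begin{equation}\label{equ:kunneth}
\bigotimes_{\beta\in\lambda}\one[\beta]\to\one[S]\to\Gamma_\lambda(\one)
\end{equation}
is an equivalence for all $S$ and $\lambda\in\Pi_S$.

\begin{lemma}\label{lem:filt}
Let $\pp$ be stratified.
\begin{enumerate}
\item $X[S]$ has a natural finite filtration with layers $Q_\lambda\otimes_{R_\lambda}\omega_\lambda(X)$, for $\lambda\in\Pi_S$. The layer $\lambda=\hat0$ is $\omega_S(X)$.
\item If $X$ is an $\ul N_T$-module, the summand $e_gX[S]$ has layers $Q_\lambda\otimes_{R_\lambda}e_{\bar g}\,\omega_\lambda(X)$, for those $\lambda$ such that $g=\bar g u_\lambda$.
\item The $\omega_T\colon\pp\dMod\to\Mod_{R_T}$ are jointly conservative tensor functors.
\end{enumerate}
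\end{lemma}
\begin{proof}
Take the limits of the diagram $\Gamma$ over lower subsets of $\Pi_S$ that grow by one element at a time. This is a tower with top $X[S]$ and fibers $G_\lambda(X)$. So (1) follows from (S3), and (2) from (S4). Conservativity follows from (1). Strong monoidality holds on generators by (S2), hence in general.
\end{proof}

\subsection{PROPs of Frobenius type}
We need an elementary splitting lemma. Let $D\colon\Pi_S^{op}\to\cV$ be a diagram. Suppose given maps $Z_\mu\to D_{\hat1}$ such that $\pi_*Z_\mu\to\pi_*D_\lambda$ vanishes unless $\mu\leq\lambda$. Say that $D$ \emph{splits at} $\lambda$ if $\bigoplus_{\mu\leq\lambda}Z_\mu\to D_\lambda$ is an equivalence.

\begin{lemma}\label{lem:split}
Suppose that $D$ splits at all $\mu<\lambda$, and let $F=\fib(D_\lambda\to\lim_{\mu<\lambda}D_\mu)$. Then $\pi_*F$ injects into $\pi_*D_\lambda$. The diagram splits at $\lambda$ if and only if $\pi_*Z_\lambda$ maps bijectively onto $\pi_*F$.
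\end{lemma}
\begin{proof}
Below $\lambda$, the diagram $\pi_*D$ is the sum over $\mu<\lambda$ of the right Kan extensions of $\pi_*Z_\mu$ from the single object $\mu$. So it has no higher limits, and $\bigoplus_{\mu<\lambda}Z_\mu\to D_\lambda\to\lim_{\mu<\lambda}D_\mu$ is an equivalence. Thus $\pi_*D_\lambda=\pi_*F\oplus\bigoplus_{\mu<\lambda}\pi_*Z_\mu$, and $\pi_*Z_\lambda$ lands in the first summand.
\end{proof}

\begin{prop}\label{prop:frob}
A PROP under $\ucom$ is of Frobenius type if and only if it is stratified and has the K\"unneth property. In that case $Q(r)\simeq Q_{\hat1}$, for $\hat 1\in\Pi_r$.
\end{prop}
\begin{proof}
We begin with consequences of (F1) alone. Order $S$ and put $Q(\lambda)=\bigotimes_{\beta\in\lambda}Q(|\beta|)$. The $q_r$ give maps $q_\lambda\colon Q(\lambda)\otimes X[\lambda]\to X[S]$. Applying (F1) once for each element of $S$ gives the projection formula
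\begin{equation}\label{equ:proj}
q_\lambda(a)\cdot y=q_\lambda(a\cdot u_*y)\quad\text{in }\pi_*(X\otimes Y)[S],
\end{equation}
for $a\in\pi_*(Q(\lambda)\otimes X[\lambda])$ and $y\in\pi_*Y[S]$. For $N\in\cU$ consider $D_\lambda=\Gamma_\lambda(\ul N)$ and $Z_\mu=Q(\mu)\otimes N(\mu)$, with the maps $q_\mu$. Taking $y=e_u$ in \eqref{equ:proj} shows that $\pi_*Z_\mu\to\pi_*D_\lambda$ vanishes unless $\mu\leq\lambda$. So Lemma \ref{lem:split} applies to these data.

If $N(\lambda)$ is a finite sum of copies of $\one$, then $\pi_*Z_\lambda$ is spanned by elements $a\otimes y$ with $a\in\pi_*Q(\lambda)$ and $y$ a basis element. Since $uv=\id$, formula \eqref{equ:proj} gives
\begin{equation}\label{equ:proj2}
q_\lambda(a\otimes y)=q_\lambda(a)\cdot v_*y .
\end{equation}

Suppose that $\pp$ is of Frobenius type. Condition (F2) says that $\bigoplus_\mu Q(\mu)\otimes N(\mu)\to\ul N[S]$ is an equivalence for $N=x^{\otimes s}$, hence for all $N$. Apply this to $N\otimes N_\lambda$. By \eqref{equ:proj}, $e_u$ acts on the summand $\mu$ as $(u_\mu)_*e_u$. It follows that $D$ splits at every $\lambda$:
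\[
\Gamma_\lambda(\ul N)\simeq\bigoplus_{\mu\leq\lambda}Q(\mu)\otimes N(\mu).
\]
This gives (S1). For $N=\one$ it gives the K\"unneth property, by comparison with (F2) for the blocks of $\lambda$. By Lemma \ref{lem:split}, $\pi_*G_\lambda(\ul N)=\pi_*(Q(\lambda)\otimes N(\lambda))$. Now \eqref{equ:proj2} gives (S2), and then (S3), on the generators $x^{\otimes s}$. Finally let $X$ be the free $\ul N_T$-module on $x^{\otimes s}$. By \eqref{equ:proj}, both idempotents in (S4) act on $\pi_*G_\lambda(X)$ as $u_*e_g$. This proves (S4).

Conversely, let $\pp$ be stratified with the K\"unneth property. For $\hat1\in\Pi_r$ put $Q(r)=G_{\hat1}(x)$, with its map to $x[r]=\pp(r,1)$. By (S2) and (S3), $G_{\hat1}(\ul N)\simeq Q_{\hat1}\otimes N(*)$. So inserting units gives equivalences $G_{\hat1}(x^{\otimes s})\to G_{\hat1}(\one)$. Both maps in (F1) lift to $G_{\hat1}(x^{\otimes2})$, because $G_{\hat 1}$ is a functor and a module over $(-)[r]$. The lifts agree after inserting units. This proves (F1).

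It remains to show that $D$ splits at $\hat1$ for $N=x^{\otimes s}$. For $S=\emptyset$ this follows from (S2) and the K\"unneth property, which gives $R_\emptyset=\one$. For $S\neq\emptyset$ first take $N=\one$ and induct on $|S|$. At $\lambda\neq\hat1$ the diagram splits by the K\"unneth property and the induction hypothesis for the blocks. At $\hat1$ it splits by Lemma \ref{lem:split} and the definition of $Q(r)$. Hence $\pi_*Q(\lambda)=\pi_*Q_\lambda$ for all $\lambda$.

Now let $N=x^{\otimes s}$. By \eqref{equ:proj2}, (S2) and (S3), the map $\pi_*Z_\lambda\to\pi_*D_\lambda$ factors through a bijection onto $\pi_*G_\lambda(\ul N)$. Lemma \ref{lem:split} and induction over $\lambda$ show that $D$ splits everywhere. This proves (F2).
\end{proof}

\subsection{Categories of comodules}
Let $\sC$ be a unital cocategory and $X$ a comodule. For a simplicial set $K$ over the nerve of $\Fin$, put
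\[
\Gamma(K,X)=\mathrm{Tot}\prod_{\sigma\in K_\bullet}X(\sigma).
\]
This is the limit of $X$ over the category of simplices of $K$, and it takes homotopy colimits in $K$ to limits. By (C1) and (C2), $X$ takes degeneracies to equivalences. So attaching a nondegenerate $m$-simplex $\sigma$ to $K$ adds a layer $X(\sigma)[-m]$. We identify categories with their nerves, and view $\Pi_S$ as a full subcategory of $S/\Fin$.

\begin{lemma}\label{lem:coind}
There are natural equivalences $X[S]\simeq\Gamma(S/\Fin,X)\simeq\Gamma(\Pi_S,X)$.
\end{lemma}
\begin{proof}
The comodule $x^{\otimes S}$ is the free $\sC$-module on $\sigma\mapsto\Map(S,S_m)$. So $X[S]$ is the limit of $X(\sigma)$ over the pairs $(\sigma,h\colon S\to S_m)$. The functor from the simplices of $S/\Fin$ to such pairs is initial. Indeed, its slice over $(\sigma,h)$ is the category of simplices of the category of lifts $S\to S_i$ of $h$, and the latter has a terminal object. This gives the first equivalence.

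For a category $I$ over $\Fin$ put $\cE_I(A)=I\times_{\Fin}\cE(A)$. Its classifying space is the colimit of the spaces $\Map(\sC(\sigma),A)$ over the simplices of $I$. By the Yoneda lemma,
\begin{equation}\label{equ:yoneda}
\Map\big(A',\Gamma(I,\sC)\big)\simeq \mathrm{Nat}\big(|\cE_I(-)|,\Map(A',-)\big).
\end{equation}
Restriction to the image of $S$ is right adjoint to the inclusion $\cE_{\Pi_S}(A)\subset\cE_{S/\Fin}(A)$. So the inclusion is an equivalence on classifying spaces, which proves the second equivalence for $X=\sC$. In general apply this to the trivial square-zero extension $\sC\oplus X$, which again satisfies (C1) and (C2).
\end{proof}

\begin{prop}\label{prop:comod}
The category $\Comod(\sC)$ is the module category of a stratified PROP $\ff_\sC$ under $\ucom$. We have
\[
\Gamma_\lambda(X)\simeq\Gamma(\Pi_{\leq\lambda},X),\qquad \omega_T(X)\simeq X(T).
\]
Moreover, $\ff_\sC$ has the K\"unneth property if and only if $\sC$ satisfies (C3).
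\end{prop}
\begin{proof}
By Lemma \ref{lem:coind}, $X[S]$ is a finite extension of shifts of the objects $X(\sigma)$, for the strictly increasing chains $\sigma$ in $\Pi_S$. So $(-)[S]$ preserves colimits. Every such chain other than the vertex $\hat0$ ends in a set smaller than $S$. Hence, by induction on $|S|$, the functors $(-)[S]$ are jointly conservative. Thus the $x^{\otimes S}$ are compact generators.

An element of $N_T(S)$ acts on the term $\sigma$ through $N_T(S)\to N_T(S_m)$. So $e_u$ kills $(X\otimes\ul N_\lambda)(\sigma)$ unless $\sigma$ lies in $\Pi_{\leq\lambda}$, and in that case it cuts out $X(\sigma)$. This gives the displayed formulas, (S1) and (S2).

The nerve of $\Pi_{<\lambda}$ is the homotopy colimit of the nerves of $\Pi_{\leq\mu}$ for $\mu<\lambda$. Therefore $G_\lambda(X)$ is the fiber of $\Gamma(\Pi_{\leq\lambda},X)\to\Gamma(\Pi_{<\lambda},X)$, and its layers come from the chains ending in $\lambda$. This gives (S4). Since $uv=\id$, the composite of $v_*\colon X(\lambda)\to\Gamma_\lambda(X)$ with evaluation at the vertex $\lambda$ is the identity. So on each layer, the map in (S3) is the equivalence $\sC(\sigma)\otimes_{\sC(\lambda)}X(\lambda)\to X(\sigma)$. This proves (S3).

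For the last claim write $\Pi_{\leq\lambda}=\prod_{\beta\in\lambda}\Pi_\beta$. Under \eqref{equ:yoneda}, the map $\one[\beta]\to\Gamma_\lambda(\one)$ is induced by the evident functor $\cE_{\Pi_{\leq\lambda}}\to\cE_{\beta/\Fin}$. This functor receives a natural transformation from the restriction functor to $\cE_{\Pi_\beta}$. Hence, by the Eilenberg--Zilber theorem, \eqref{equ:kunneth} is obtained by applying $\Gamma(\Pi_{\leq\lambda},-)$ to the restriction maps
\[
\kappa_\sigma\colon\bigotimes_{\beta\in\lambda}\sC(\sigma_\beta)\to\sC(\sigma),
\]
where $\sigma_\beta$ is the component of $\sigma$ in $\Pi_\beta$. So (C3) implies the K\"unneth property.

Conversely, assume the K\"unneth property. The case $\lambda=\hat0$ is (C3) for vertices, and (C3) for bijections follows. For the other surjections $S\to\lambda$ we induct on $|S|-|\lambda|$. By induction, $\kappa_\sigma$ is an equivalence on all vertices and edges of $\Pi_{\leq\lambda}$ except possibly the edge $\hat0<\lambda$. By (C1) it is an equivalence on all nondegenerate simplices of higher dimension. Since it is an equivalence after applying $\Gamma$, it is one on the remaining edge too. Finally, an arbitrary map $f\colon S\to T$ factors as a surjection $f'\colon S\to T'$ followed by an injection. Then $\sC(f)\simeq\sC(f')\otimes_{\sC(T')}\sC(T)$ by (C1) and (C2), and (C3) for $f$ follows.
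\end{proof}

\section{The proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{The cocategory of a stratified PROP}
We construct an inverse to $\sC\mapsto\ff_\sC$ by a Tannakian argument. Let $\pp$ be a PROP under $\ucom$ and $A\in\CAlg(\cV)$. An \emph{$A$-point of $\pp$ over $T$} is a tensor functor $\pp\dMod\to\Mod_A$ extending the functor $A\otimes\ev_T$ on $\cU$. Points form an $\infty$-category over $\Fin$, namely
\[
\cP(A)=\Fun^\otimes(\pp\dMod,\Mod_A)\times_{\Fun^\otimes(\cU,\Mod_A)}\Fin .
\]
Let $\cP(A)(\sigma)$ be the space of lifts of $\sigma$. By \eqref{equ:end},
\begin{equation}\label{equ:adj}
\Map_{\ucom/}(\pp,\ff_\sC)\simeq\int_{\sigma\in\bD}\cP(\sC(\sigma))(\sigma).
\end{equation}

Now let $\pp$ be stratified. By (S2), $\omega_T$ is an $R_T$-point over $T$. It sends the compact generators to compact objects, so its right adjoint preserves colimits. This right adjoint is therefore $W_T\otimes_{R_T}-$ for a commutative algebra $W_T$ over $R_T\otimes\ul N_T$. By adjunction and (S2),
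\begin{equation}\label{equ:W}
W_T[S]\simeq R_T\otimes N_T(S).
\end{equation}

\begin{lemma}\label{lem:rep}
The functors $A\mapsto\cP(A)(\sigma)$ are corepresented by a unital cocategory $\sC_\pp$. For $f\colon S\to T$ we have
\[
\sC_\pp(T)=R_T,\qquad \sC_\pp(f)=e_f\,\omega_S(W_T).
\]
\end{lemma}
\begin{proof}
\emph{Vertices.} A map $b\colon R_T\to A$ gives the point $\omega_b=A\otimes_{R_T}\omega_T$. Conversely let $\omega$ be a point over $T$. The mate of its identification on $\cU$ is a monoidal map $X[T]\to\omega(X)$. Substituting $X\otimes\ul N_T$ and inverting $e_{\id}$ gives a monoidal map $\theta\colon\omega_T\to\omega$. Its value on $\one$ is a map $b\colon R_T\to A$. The induced map $\omega_b\to\omega$ respects the identifications on $\cU$, so it is an equivalence. Thus the composite $\cP(A)(T)\to\Map(R_T,A)\to\cP(A)(T)$ is homotopic to the identity.

The other composite is natural in $A$, so it is an equivalence provided that $\theta$ is one for $\omega=\omega_T$. In that case there are two maps from $\omega_T(X)$ to the summand $e_{\id}\otimes e_{\id}$ of $(X\otimes\ul N_T\otimes\ul N_T)[T]$, one for each factor $\ul N_T$. One of them is the equivalence $\omega_T(X)\simeq e_{\id}\,\omega_T(X\otimes\ul N_T)$, and the other is $\theta$ followed by this equivalence. They differ by exchanging the two factors. So $\theta$ is an equivalence.

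\emph{Edges.} Fix $a\colon R_S\to A$ and $b\colon R_T\to A$, and let $\omega_b^R$ be the right adjoint of $\omega_b$. By passing to mates, monoidal maps $\omega_a\to\omega_b$ correspond to monoidal maps $\omega_a\omega_b^R\to\id$. Linear, colimit preserving, lax symmetric monoidal endofunctors of $\Mod_A$ are the same as commutative $A\otimes A$-algebras. The identity corresponds to $A$, and $\omega_a\omega_b^R$ corresponds to $A\otimes_{R_S}\omega_S(W_T)\otimes_{R_T}A$. So the space of maps $\omega_a\to\omega_b$ is the space of $R_S\otimes R_T$-algebra maps $\omega_S(W_T)\to A$. The same computation for $\cU$ gives $\Map(N_T(S),A)$. Hence the maps lying over $f$ are those that send $e_f$ to $1$.

Since $\cP(A)$ is an $\infty$-category, the spaces $\cP(A)(\sigma)$ are iterated fiber products of those for vertices and edges. So they are corepresentable, and (C1) holds.

\emph{Unitality.} Let $j\colon T'\to T$ be injective. By Lemma \ref{lem:filt}(2) and \eqref{equ:W},
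\[
\sC_\pp(j)=e_j\,\omega_{T'}(W_T)\simeq e_jW_T[T']\simeq R_T .
\]
This is the first half of (C2). The universal morphism over $j$ is then a map of $R_T$-points $R_T\otimes_{R_{T'}}\omega_{T'}\to\omega_T$. Its mate gives a map of $\ul N_T$-algebras
\[
W_T\to W_{T'}\otimes_{R_{T'}}R_T .
\]
On $(-)[S]$ this is the restriction map $R_T\otimes N_T(S)\to R_T\otimes N_{T'}(S)$. So it is an equivalence on $e_g(-)[S]$ for every $g$ with image in $T'$. By Lemma \ref{lem:filt}(2) and induction on $|S|$, it is an equivalence on $e_g\,\omega_S$ for every such $g$. For $g=jf$ this is the map $\sC_\pp(jf)\to\sC_\pp(f)\otimes_{R_{T'}}R_T\simeq\sC_\pp(f,j)$, which proves the second half.
\end{proof}

By \eqref{equ:adj}, the functor $\pp\mapsto\sC_\pp$ from stratified PROPs to unital cocategories is left adjoint to $\sC\mapsto\ff_\sC$.

\subsection{The adjunction is an equivalence}

\begin{lemma}\label{lem:counit}
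In $\Comod(\sC)$ we have $W_T(\sigma)\simeq\prod_{h\colon S_m\to T}\sC(\sigma,h)$, where $(\sigma,h)$ is the chain $\sigma$ extended by $h$. The counit $\sC_{\ff_\sC}\to\sC$ is an equivalence.
\end{lemma}
\begin{proof}
By (C1), the product defines a Hopf comodule $W'$, which is an algebra over $\sC(T)\otimes\ul N_T$. Let $g\colon S\to T$. The cosimplicial object computing $e_gW'[S]=e_g\Gamma(S/\Fin,W')$ is the d\'ecalage, at the vertex $g$, of the one computing $\Gamma(S/\Fin,\sC)$. It is split by appending $\id_T$, and its totalization is $\sC(T)$. So $W'[S]\simeq\sC(T)\otimes N_T(S)$. The map $W'(T)\to\sC(\id_T)\to\sC(T)$ is adjoint to a map $W'\to W_T$ of algebras over $\sC(T)\otimes\ul N_T$. By \eqref{equ:W} this is an equivalence.

The counit classifies the tautological points $X\mapsto X(T)$ and the coaction maps between them. On vertices it is an equivalence because $\omega_T(X)=X(T)$. On an edge $f$ it is the coaction of $W_T$ followed by the map $W_T(T)\to\sC(T)$. By the formula just proved this is the composite $\sC(f)\to\sC(f,\id_T)\to\sC(f)$ of a face and a degeneracy, which is the identity. By (C1) the counit is an equivalence on all chains.
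\end{proof}

\begin{lemma}\label{lem:cons}
The functor $\pp\mapsto\sC_\pp$ is conservative.
\end{lemma}
\begin{proof}
Let $\Phi\colon\pp\to\pp'$ induce an equivalence of cocategories, and mark the data of $\pp'$ by primes. Then $R_T\simeq R'_T$, so $\omega_T\to\omega'_T\Phi$ is an equivalence by (S2). The canonical map $\Phi W_T\to W_T'$ becomes $\prod_f\sC_\pp(f)\to\prod_f\sC_{\pp'}(f)$ after applying $\omega'_S$. By Lemma \ref{lem:filt}(3) it is an equivalence. In view of \eqref{equ:W}, the map $W_T[S]\to(\Phi W_T)[S]$ is then an equivalence too.

We show by induction over $\lambda\in\Pi_S$ that $Q_\lambda\to Q'_\lambda$ is an equivalence. Apply Lemma \ref{lem:filt}(2) to the equivalence $e_uW_\lambda[S]\to e_u(\Phi W_\lambda)[S]$. Its layers are the maps
\[
Q_\mu\otimes_{R_\mu}\sC_\pp(\mu\to\lambda)\to Q'_\mu\otimes_{R_\mu}\sC_\pp(\mu\to\lambda),\qquad \mu\leq\lambda .
\]
Those with $\mu<\lambda$ are equivalences by induction. So the last one, which is $Q_\lambda\to Q_\lambda'$, is an equivalence as well.

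Now Lemma \ref{lem:filt}(1) shows that $X[S]\to(\Phi X)[S]$ is an equivalence for all $X$. Taking $X=x^{\otimes s}$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
An adjunction with invertible counit and conservative left adjoint is an equivalence. So $\sC\mapsto\ff_\sC$ is an equivalence from unital cocategories to stratified PROPs. By Propositions \ref{prop:frob} and \ref{prop:comod}, it restricts to an equivalence from unital Hopf cooperads to PROPs of Frobenius type. Proposition \ref{prop:comod} also identifies $\Comod(\sC)$ with $\ff_\sC\dMod$, as tensor categories under $\cU$. The configuration space condition and the condition defining homotopy algebras both say that the maps $X[1]^{\otimes r}\to X[r]$ are equivalences.
\end{proof}

\section{Manifolds and the proof of Theorem \ref{thm:mfd}}\label{sec:mfd}

A $\xi$-structure on a smooth $n$-manifold is a lift of its tangent bundle along $\xi$. Let $\Disk^\xi$ be the $\infty$-category of finite disjoint unions of copies of $\R^n$ with $\xi$-structure, and embeddings. It maps to $\Fin$ by taking components. Let $E(\sigma)$ be the space of lifts of $\sigma$ to $\Disk^\xi$. For a $\xi$-manifold $M$, let $E_M(\sigma)$ be the space of lifts to $\Disk^\xi_{/M}$. Writing $\Conf_r(\xi)\to B$ for the fiberwise configuration space, we have
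\[
E(T)\simeq B^T,\qquad E(f\colon S\to T)\simeq\prod_{t\in T}\Conf_{f^{-1}(t)}(\xi),\qquad E_M(T)\simeq\Conf_T(M).
\]
Put $\sC_\xi=C^*(E)$ and $X_M=C^*(E_M)$.

\begin{lemma}
$\sC_\xi$ is a unital Hopf cooperad, and $X_M$ is a Hopf comodule.
\end{lemma}
\begin{proof}
The analogous conditions hold for the spaces $E$ and $E_M$, with fiber products in place of tensor products. We must pass to cochains. Stratify $\xi^{\oplus r}$ by its diagonals. The strata are copies of $\Conf_j(\xi)$, with normal bundles pulled back from the oriented bundles $\xi^{\oplus(r-j)}$. Gysin sequences and induction on $r$ show that the local system $z\mapsto C^*(\Conf_r(\xi_z))$ on $B$ lies in the thick subcategory generated by the constant one. The same then holds for the external products of these systems on $B^T$.

It follows that
\[
C^*(E(f))\otimes_{C^*(B^T)}C^*(Y)\to C^*(E(f)\times_{B^T}Y)
\]
is an equivalence for every space $Y$ over $B^T$, because the corresponding statement holds for the constant system. This gives (C1) and the comodule condition. In the same way, (C3) reduces to the smallness of $B$. Condition (C2) is inherited directly from the spaces.
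\end{proof}

By Lemma \ref{lem:coind},
\[
X_M[S]\simeq C^*\Big(\colim_{U\in\Disk^\xi_{/M}}U^S\Big),
\]
since $U\simeq\pi_0U$. The colimit may be taken over the poset of open subsets $U\subset M$ that are finite disjoint unions of disks \cite[Proposition 5.5.2.13]{HA}. The $U$ containing a given tuple of points form a cofiltered poset. So the colimit is $M^S$, by the Seifert--van Kampen theorem \cite[Theorem A.3.1]{HA}. Thus $X_M[S]\simeq C^*(M^S)$, naturally in $M$. If $M$ is small, $X_M$ is therefore of configuration space type, and Theorem \ref{thm:main} makes $C^*(M)$ a homotopy $\ff_\xi$-algebra.

It remains to compute $Q(r)$. Repeat the argument, and that of Lemma \ref{lem:coind}, with only the non-constant maps $S\to\pi_0U$. This replaces $U^S$ by the open set of tuples meeting at least two components of $U$. The colimit of these is the complement of the small diagonal $M\subset M^S$. Hence
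\[
G_{\hat1}(X_M)\simeq C^*(M^S,M^S\setminus M).
\]
By Lemma \ref{lem:counit}, the comodule $W_*$ for the one-point set is the limit over $z\in B$ of the comodules $X_{\xi_z}$. The unit $\one\to W_*$ is an equivalence on $\omega_*$, hence on $G_{\hat1}$ by (S3). Therefore
\begin{equation}\label{equ:thom}
Q(r)\simeq G_{\hat1}(W_*)\simeq C^*(\xi^{\oplus r},\xi^{\oplus r}\setminus\xi)\simeq\widetilde C^*\big(\mathrm{Th}(\xi^{\oplus(r-1)})\big).
\end{equation}
The Thom isomorphism completes the proof of Theorem \ref{thm:mfd}. \hfill\qed

\section{Oriented manifolds and the proof of Theorem \ref{thm:oriented}}\label{sec:oriented}

From now on $k=\Q$, and $\xi$ is oriented.

\subsection{The cohomology PROP}
Let $H=H^*(B)$, and let $e\in H^n$ be the Euler class of $\xi$. Let $\Delta\in H^n\ff_\xi(2,0)$ be the image of the Thom class in $Q(2)$. On a $\xi$-manifold $M$ it acts by the image of the Thom class of $(M^2,M^2\setminus M)$, which is the diagonal class.

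\begin{lemma}\label{lem:cohom}
$H^*\ff_\xi$ is the PROP of $n$-Frobenius algebras $A$ with an algebra map $H\to A$ that sends $e$ to the Euler class of $A$.
\end{lemma}
\begin{proof}
We have $H=H^*\ff_\xi(1,0)$. The Thom class is $(-1)^n$-symmetric and restricts to $e$ on the diagonal. It satisfies the Frobenius relation by \eqref{equ:proj}. So the stated PROP maps to $H^*\ff_\xi$.

An operation in the stated PROP is a linear combination of products, in $A^{\otimes r}$, of inputs, elements of $H$ and classes $\Delta_{ij}$. The relations move elements along any $\Delta_{ij}$, and they imply $\Delta_{ij}\Delta_{jl}=\Delta_{ij}\Delta_{il}$ and $\Delta_{ij}^2=e\Delta_{ij}$. So the operations are spanned by the following normal forms. The outputs are partitioned into blocks. A block $\{i_1<\dots<i_l\}$ carries $\Delta_{i_1i_2}\cdots\Delta_{i_1i_l}$, multiplied at $i_1$ by a basis element of $H$ and by some of the inputs.

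In $\ff_\xi$, the relative cup product $\Delta_{12}\cdots\Delta_{1r}$ is a Thom class in \eqref{equ:thom}. By (F2), the normal forms therefore map to a basis of $H^*\ff_\xi$.
\end{proof}

For $B=*$ this gives $\uifrob_n$. For $B=BSO(n)$ it gives $\ufrob_n[p]$, because $H$ is the polynomial ring on the $p_i$ with $1\leq i<n/2$, together with $e$ if $n$ is even. For odd $n$ note that $E=0$ by symmetry, so that $\ufrob_n=\uifrob_n$.

\subsection{Weights and even dimensions}
Let $\cV^{gr}$ be the category of rational complexes with an extra $\Z$-grading by weight. Forgetting weights is a conservative tensor functor to $\cV=\Mod_\Q$. By Lemma \ref{lem:coind}, a lift of $\sC$ to $\cV^{gr}$ gives a lift $\ff_\sC^{gr}$ of $\ff_\sC$. Call a class \emph{pure} if its weight equals its degree.

\begin{lemma}\label{lem:pure}
If $\sC$ has a lift to $\cV^{gr}$ in which $H^*\ff_\sC$ is pure, then $\ff_\sC\simeq H^*\ff_\sC$ under $\ucom$.
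\end{lemma}
\begin{proof}
Let $L_j$ be $\Q$ in degree and weight $j$. Let $\mathcal T\subset\ff_\sC^{gr}\dMod$ consist of the finite sums of objects $L_j\otimes x^{\otimes r}$. By purity, its mapping spectra are concentrated in degree zero. So $\mathcal T$ is an ordinary additive symmetric monoidal category, determined by the cohomology PROP.

The inclusion extends to a colimit preserving symmetric monoidal functor from the category of additive presheaves of spectra on $\mathcal T$ (see \cite[Section 4.8.1]{HA}, and compare \cite{Aoki}). It is fully faithful on compact generators and hits compact generators, so it is an equivalence. The same reasoning applies, compatibly, to $\ucom$ and to the strict PROP $H^*\ff_\sC$. We obtain an equivalence of graded module categories under the graded version of $\cU$. Now apply $-\otimes_{\cV^{gr}}\cV$. This keeps the compact generators and forgets the weights on their $\Hom$'s, so it recovers the ungraded module categories.
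\end{proof}

\begin{cor}\label{cor:pois}
For $n\geq2$ we have $\ff_{\Pois_n^c}\simeq\uifrob_n$ under $\ucom$.
\end{cor}
\begin{proof}
The unital little disks operad is rationally formal as a Hopf operad \cite{Fresse,FW}. So $\Pois_n^c\simeq\sC_\xi$ for $B=*$, and the cohomology PROP is $\uifrob_n$. Give the algebra generators of $\Pois_n^c$, of degree $n-1$, the weight $n$. In general
\begin{equation}\label{equ:Q2}
Q(2)\simeq\fib\big(\sC(*)\to\sC(\{1,2\}\to *)\big),
\end{equation}
and here $\Delta$ is the boundary of a generator. So $\Delta$ is pure, and Lemma \ref{lem:pure} applies.
\end{proof}

We use the main theorem of \cite{BCH}: for $n\geq3$, the diagram of commutative algebras on the dendroidal category that assigns to a tree the rational cochains of the $SO(n)$-homotopy orbits of the nerve of the little $n$-disks operad is formal. Now $\sC_n^\ori(\sigma)$ is naturally the tensor product of these algebras over the trees of the forest $\sigma$; see \cite[Proposition 3.2]{BCH}. Hence
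\begin{equation}\label{equ:BCH}
\sC_n^\ori\simeq H^*\sC_n^\ori\qquad(n\geq3).
\end{equation}

\begin{lemma}\label{lem:weights}
For $n\geq2$ the cooperad $\sC_n^\ori$ has a lift to $\cV^{gr}$ in which $H^*(BSO(n))$ is pure.
\end{lemma}
\begin{proof}
For $n\geq3$ use \eqref{equ:BCH}, with weight equal to degree.

For $n=2$ we follow the method of \cite{Tam,Sev}. The little disks operad is the classifying space of the operad $\mathsf{PaB}$ of parenthesized braid groupoids. The rotation action is the action of $B\Z$ by full twists. A rational Drinfeld associator gives a map of unital operads $\mathsf{PaB}\to\exp\hat{\mathfrak t}$, where $\mathfrak t$ is the operad of Drinfeld--Kohno Lie algebras. It sends the full twist to the central element $\exp\sum_{i<j}t_{ij}$. It also induces quasi-isomorphisms from the polynomial cochains of $\exp\hat{\mathfrak t}(r)$ to the cochains of $\mathsf{PaB}(r)$; see \cite[Chapters I.10 and II.14]{Fresse}.

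The action of $B\Z$ extends to an action of $B\mathbb G_a$ on $\exp\hat{\mathfrak t}$. The polynomial cochains of $\mathbb G_a$ compute the cohomology of $\Z$. So the polynomial cochains of the Borel constructions for $B\mathbb G_a$ model $\sC_2^\ori$. Grade them by giving weight $2$ to the functions dual to the $t_{ij}$ and to the coordinate of $\mathbb G_a$. Then $e\in H^2(BSO(2))$ has weight $2$.
\end{proof}

Let $n$ be even, and choose such a lift. The class $\Delta$ spans the one-dimensional space $H^nQ(2)$, so it is homogeneous. It maps to the nonzero pure class $e$, so it is pure. By Lemma \ref{lem:cohom} the whole cohomology PROP is pure, and Lemma \ref{lem:pure} gives $\ff_n^\ori\simeq\ufrob_n[p]$. Restricting the algebras of Theorem \ref{thm:mfd} along $\ufrob_n\to\ufrob_n[p]$ gives a natural Frobenius structure on oriented manifolds, hence on $\xi$-manifolds. This proves Theorem \ref{thm:oriented} for even $n$.

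\subsection{Odd dimensions}
Let $n$ be odd and put $p=p_{(n-1)/2}$. The space $\Conf_2(\xi)$ is equivalent to the sphere bundle of $\xi$. Let $\epsilon$ be half the Euler class of its vertical tangent bundle. Then
\begin{equation}\label{equ:sphere}
H^*(\Conf_2(\xi))=H\oplus H\epsilon,\qquad \epsilon^2=p(\xi)/4 .
\end{equation}
The class $\epsilon$ has fiber integral $1$, and it changes sign when the two points are exchanged.

\emph{Necessity of $p(\xi)=0$.} Suppose given a natural Frobenius structure, and put $\pp=\ufrob_n=\uifrob_n$. Restrict the structure to $\Disk^\xi$ and dualize. This gives a functor $\Disk^\xi\to\cP(\Q)$ over $\Fin$. By Lemma \ref{lem:rep} it amounts to natural maps $E(\sigma)\to\Map(\sC_\pp(\sigma),\Q)$, that is, to a morphism $\phi\colon\sC_\pp\to\sC_\xi$.

The corresponding morphism $\pp\to\ff_\xi$ sends $\Delta$ to the given natural family of diagonals, viewed as a class in
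\[
\ff_\xi(2,0)\simeq\lim_{U\in\Disk^\xi}C^*(U^2).
\]
Its restriction to $\lim_{U\to M}C^*(U^2)\simeq C^*(M^2)$ is the diagonal class of $M$. The $n$-torus has a $\xi$-structure and a nonzero diagonal class. So the image of $\Delta$ is nonzero.

By \eqref{equ:Q2}, the cohomology of $\sC_\pp(\{1,2\}\to*)$ is $\Q\oplus\Q\eta$, where $\eta$ is the antisymmetric class of degree $n-1$ with boundary $\Delta$. The class $\eta^2$ is symmetric, hence a scalar. The automorphism $\Delta\mapsto2\Delta$ of $\pp$ multiplies it by $4$, so $\eta^2=0$. Now $\phi(\eta)$ is antisymmetric and has nonzero boundary. As $B$ is connected, it is a nonzero multiple of $\epsilon$. So $p(\xi)=0$ by \eqref{equ:sphere}.

\emph{Sufficiency.} Suppose that $p(\xi)=0$, so that $n\geq3$. Put $\mathsf H=H^*\sC_n^\ori$. By \eqref{equ:BCH} there is a morphism $\mathsf H\to\sC_\xi$. Let $\epsilon_{ij}$ be the pullback of the universal class $\epsilon$ by the points $i$ and $j$. These classes are compatible with cocomposition, and on the fiber they restrict to the generators of $\Pois_n^c$. By Leray--Hirsch, $\mathsf H(\sigma)$ is free over $H^*(BSO(n))^{\otimes S_m}$. We have
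\[
\epsilon_{ji}=-\epsilon_{ij},\qquad\epsilon_{ij}^2=p/4,\qquad\epsilon_{ij}\epsilon_{jl}+\epsilon_{jl}\epsilon_{li}+\epsilon_{li}\epsilon_{ij}=-p/4 .
\]
By freeness and the localization theorem, the last relation can be checked on the fixed points $\Conf_r(\R)$ of a maximal torus. There $2\epsilon_{ij}$ is a fixed square root of $p$, with a sign given by the order of the two points, and the relation is immediate. These relations reduce to those of $\Pois_n^c$ modulo $p$.

Let $\mathsf K(\sigma)=\Q[p]^{\otimes S_m}$. This is the free commutative algebra on a shift of the diagram $\sigma\mapsto x(S_m)$. By Lemma \ref{lem:coind}, morphisms from $\mathsf K$ to a unital cocategory $\sC$ are classified by $H^{2n-2}\sC(*)$. So the composite $\mathsf K\to\mathsf H\to\sC_\xi$ factors through the augmentation $\mathsf K\to\Q$. We obtain a morphism $\mathsf H\otimes_{\mathsf K}\Q\to\sC_\xi$. By freeness its source is the ordinary quotient of $\mathsf H$ by the classes $p$, which receives a map from $\Pois_n^c$ through the $\epsilon_{ij}$.

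Theorem \ref{thm:main} and Corollary \ref{cor:pois} turn the composite into a morphism $\ufrob_n\to\ff_\xi$. By \eqref{equ:Q2} it sends $\Delta$ to a nonzero multiple of the Thom class. After rescaling $\Delta$, restriction along it is a natural Frobenius structure. This proves part (2).

Finally, $p\neq0$ in $H^*(BSO(n))$. An equivalence $\ufrob_n[p]\simeq\ff_n^\ori$ under $\ucom$ could be adjusted by an automorphism so as to induce the isomorphism of Lemma \ref{lem:cohom}. It would then give a natural Frobenius structure on oriented manifolds, contradicting part (2). This completes the proof of Theorem \ref{thm:oriented}. \hfill\qed

\begin{thebibliography}{99}
\bibitem{Aoki} K. Aoki, \emph{The weight complex functor is symmetric monoidal}, arXiv:1904.01384.
\bibitem{Barwick} C. Barwick, \emph{From operator categories to higher operads}, Geom. Topol. 22 (2018).
\bibitem{BCH} P. Boavida de Brito, J. Cirici and G. Horel, \emph{Equivariant formality of the little disks operad}, arXiv:2501.03726.
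\bibitem{BW} P. Boavida de Brito and M. Weiss, \emph{Spaces of smooth embeddings and configuration categories}, J. Topol. 11 (2018).
\bibitem{Fresse} B. Fresse, \emph{Homotopy of operads and Grothendieck--Teichm\"uller groups}, Parts 1 and 2, Math. Surveys Monogr. 217, AMS, 2017.
\bibitem{FW} B. Fresse and T. Willwacher, \emph{The intrinsic formality of $E_n$-operads}, J. Eur. Math. Soc. 22 (2020).
\bibitem{GHN} D. Gepner, R. Haugseng and T. Nikolaus, \emph{Lax colimits and free fibrations in $\infty$-categories}, Doc. Math. 22 (2017).
\bibitem{JF} T. Johnson-Freyd, \emph{Chains($\R$) does not admit a geometrically meaningful properadic homotopy Frobenius algebra structure}, arXiv:1308.3423.
\bibitem{KW} A. Khoroshkin and T. Willwacher, \emph{Real models for the framed little $n$-disks operads}, arXiv:1705.08108.
\bibitem{KK} M. Krannich and A. Kupers, \emph{$\infty$-operadic foundations for embedding calculus}, arXiv:2409.10991.
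\bibitem{LS} P. Lambrechts and D. Stanley, \emph{Poincar\'e duality and commutative differential graded algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).
\bibitem{HA} J. Lurie, \emph{Higher Algebra}, 2017.
\bibitem{NW} F. Naef and T. Willwacher, \emph{Homotopy Frobenius structures on the cohomology of a manifold}, arXiv:2606.28466.
\bibitem{PetGT} D. Petersen, \emph{Minimal models, GT-action and formality of the little disk operad}, Selecta Math. 20 (2014).
\bibitem{PetConf} D. Petersen, \emph{Cohomology of generalized configuration spaces}, Compos. Math. 156 (2020).
\bibitem{RZ} D. Reutter and M. Zetto, \emph{Enriched $\infty$-categories as marked module categories}, arXiv:2501.07697.
\bibitem{Sev} P. \v Severa, \emph{Formality of the chain operad of framed little disks}, Lett. Math. Phys. 93 (2010).
\bibitem{Tam} D. Tamarkin, \emph{Formality of chain operad of little discs}, Lett. Math. Phys. 66 (2003).
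\bibitem{Wil} T. Willwacher, \emph{Models for configuration spaces of points via obstruction theory I}, arXiv:2302.07369.
\end{thebibliography}

\end{document}
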